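\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\dbars}{\bar{\partial}^{*}}
\newcommand{\leb}{\mathcal{L}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\tB}{\widetilde{\Box}}
\newcommand{\tD}{\widetilde{D}}
\newcommand{\dom}{\operatorname{dom}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}

\title[Sobolev regularity of the $\dbar$-Neumann operator]{A necessary and sufficient condition for Sobolev regularity of the $\dbar$-Neumann operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 \emph{Mathematics Subject Classification}: 32W05, 35N15, 32A25}
\keywords{$\dbar$--Neumann operator, exact regularity, compactness, D'Angelo form, essential spectral radius}

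\begin{abstract}
Let $\Omega$ be a smooth bounded pseudoconvex domain in $\C^{n}$. From the $\dbar$--Neumann operator $N_{q}$ on $\leb^{2}$ and the D'Angelo form of $b\Omega$, we build a single bounded operator $K_{q}$. We prove that $N_{q}$ is continuous on $W^{s}$ if and only if $s$ times the essential spectral radius of $K_{q}$ is less than one. Thus $N_{q}$ is exactly regular if and only if $K_{q}$ is a Riesz operator. A similar formula gives the critical exponent of the Bergman projection. As consequences, the range of regularity is never closed at a finite endpoint, a priori estimates on an interval $[0,s]$ are genuine estimates, and regularity is decided separately on the connected components of the obstruction to compactness.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\Omega$ is a bounded pseudoconvex domain in $\C^{n}$, $n\geq 2$, with $C^{\infty}$ boundary. We write $\leb^{2}_{(0,q)}(\Omega)$ for the $(0,q)$--forms with square integrable coefficients, the forms $d\bar z_{J}$ being orthonormal at each point, and $W^{s}$ for the forms with coefficients in the Sobolev space $W^{s}(\Omega)$. The norms are $\|\cdot\|$ and $\|\cdot\|_{s}$. For $1\leq q\leq n$, the complex Laplacian $\Box_{q}=\dbar\dbars+\dbars\dbar$ has a bounded inverse $N_{q}$, the $\dbar$--Neumann operator (\cite{H65}). The Bergman projection is $P=I-\dbars N_{1}\dbar$. One of these operators is called \emph{exactly regular} if it is continuous on $W^{s}$ for every $s\geq 0$. The book \cite{S10} contains the background that we use.

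Which domains have this property is a central question of the theory, and there is a long line of sufficient conditions. Compactness of $N_{q}$ is one (\cite{KN}). A plurisubharmonic defining function is another (\cite{BS91}), and so is a suitable exactness of the D'Angelo form at the points of infinite type (\cite{BS93}). These were unified in \cite{S08}, with further extensions in \cite{Har, WYZ25}. Other results start from the Diederich--Forn\ae ss index (\cite{K99, BC, LS}). In the opposite direction, regularity fails on the worm domains, both in Sobolev norms (\cite{Bar}) and in $C^{\infty}(\overline{\Omega})$ (\cite{Ch}). The general equivalences known to us, such as those in \cite{BB, BS90}, exchange one statement about Sobolev norms for another.

Ayy\"{u}r\"{u} and Straube (\cite{AS}) study intersections of domains as a test of how well the obstruction to compactness is understood. They point out that this obstruction can be identified abstractly, following \cite{CS}. A function $f\in C(\overline{\Omega})$ is a compactness multiplier if $u\mapsto fu$ is compact from $\dom(\dbar)\cap\dom(\dbars)$ to $\leb^{2}_{(0,q)}(\Omega)$. These functions form a closed ideal, so they are exactly the continuous functions that vanish on a certain compact set $Z_{q}\subset b\Omega$, and $N_{q}$ is compact precisely when $Z_{q}$ is empty. The set is subtle: it can be empty although $b\Omega$ contains an analytic disc (\cite{WYZ26}).

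Compactness owes much of its importance to the Sobolev estimates it implies. We therefore ask what the obstruction to these estimates is, and where it is located. Our answer is an explicit bounded operator $K_{q}$ on $\leb^{2}$, made from $N_{q}$ and the D'Angelo form, whose definition involves no Sobolev norms. If $\kappa_{q}$ is its essential spectral radius, then on every smooth bounded pseudoconvex domain (Theorem \ref{main})
\[
N_{q}\ \text{is continuous on}\ W^{s}\quad\Longleftrightarrow\quad s\,\kappa_{q}<1\;.
\]
Compactness of $N_{q}$ makes $K_{q}$ compact. Exact regularity is equivalent to the weaker property $\kappa_{q}=0$, that is, to $K_{q}$ being a Riesz operator. Theorem \ref{berg} is the corresponding result for $P$. We obtain the following consequences.
\begin{enumerate}[(1)]
\item If $N_{q}$ or $P$ is continuous on $W^{s}$, it is continuous on $W^{s+\varepsilon}$ for some $\varepsilon>0$.
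\item A priori estimates for $N_{q}$ at all levels $t\in[0,s]$ imply continuity on $W^{s}$. No regularization procedure is needed.
\item Along any line of smooth weights, the weighted Bergman projection is exactly regular either for all parameters, or only for a polar set of them (Corollary \ref{weights}).
\item Regularity is decided near the connected components of $Z_{q}$, one at a time (Theorem \ref{local}).
\end{enumerate}
The criterion is operator theoretic, as is the compactness estimate. We do not reduce it to pointwise geometry of the boundary. It concerns Sobolev estimates without loss, and it does not characterize regularity in $C^{\infty}(\overline{\Omega})$.

The closest earlier work is \cite{Ch}. There, on the worm domains, the problem is conjugated by a fractional derivative and the bad exponents are read off from a family of ordinary differential operators. The same principle underlies \cite{Bar} and Kondrat'ev's theory of conical points (\cite{Kon}). Those arguments use a dilation invariant model; we have none, and work modulo compact operators instead. That the D'Angelo form governs commutators with transverse derivatives goes back to \cite{BS93}; see \cite{HL} for formulas with integer powers. Consequence (1) is in the spirit of \v{S}ne\u{\i}berg's theorem (\cite{Sn}). Section \ref{secberg} uses Kohn's weights (\cite{K73}) and an identity from \cite{BS90}.

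\section{The critical exponent of the $\dbar$--Neumann operator}

Fix $q$ with $1\leq q\leq n$. Set $\Hs=\dom(\dbar)\cap\dom(\dbars)\subset\leb^{2}_{(0,q)}(\Omega)$, and
\[
D=\dbar+\dbars:\Hs\longrightarrow\leb^{2}_{(0,q+1)}(\Omega)\oplus\leb^{2}_{(0,q-1)}(\Omega)\;.
\]
With the norm $\|Du\|$, $\Hs$ is a Hilbert space. The subspace $\mathscr{C}$ of forms in $\Hs$ that are smooth on $\overline{\Omega}$ is dense, and
\begin{equation}\label{basic}
\|u\|+\sum_{k}\|\partial u/\partial\bar z_{k}\|+\|u_{\mathrm{norm}}\|_{1}+\|\psi u\|_{1}\lesssim\|Du\|\;.
\end{equation}
Here $u_{\mathrm{norm}}$ is the normal component near $b\Omega$, and $\psi\in C^{\infty}_{0}(\Omega)$ is fixed (\cite{S10}, Chapter 2). In particular, continuous functions that vanish on $b\Omega$ are compactness multipliers.

We regard $\Hs\subset\leb^{2}\subset\Hs^{*}$, where $\Hs^{*}$ is the antidual, with norm $\|\cdot\|_{*}$. Adjoints of operators defined on $\Hs$ take values in $\Hs^{*}$. Thus $\Box=D^{*}D:\Hs\to\Hs^{*}$ is an isomorphism, with inverse $N=N_{q}$. We write $F\equiv F'$ if $F-F'$ is compact, and $\|F\|_{e}$ for the distance from $F$ to the compact operators.

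Let $r$ be the distance to $b\Omega$, and $J$ the complex structure. Near $b\Omega$, the fields
\[
T=J\nabla r\;,\qquad Y_{k}=\frac{\partial}{\partial z_{k}}-4\frac{\partial r}{\partial z_{k}}\sum_{l}\frac{\partial r}{\partial\bar z_{l}}\frac{\partial}{\partial z_{l}}\quad(1\leq k\leq n)
\]
are tangent to the level sets of $r$. The $Y_{k}$ span the complex tangential vectors of type $(1,0)$, and $T$ is a unit vector orthogonal to them. Let $\theta$ be the real $1$--form on $b\Omega$ that annihilates the $Y_{k}$ and has $\theta(T)=1$. The D'Angelo form is given on complex tangential fields $X$ by $\alpha(X)=\theta([T,X])$. Choose a smooth $(0,1)$--form $\beta$ on $\overline{\Omega}$ with
\begin{equation}\label{beta}
\beta=\sum_{k}\alpha(\overline{Y_{k}})\,d\bar z_{k}\quad\text{at points of } b\Omega\;.
\end{equation}
Set $Bu=\beta\wedge u-(\beta\wedge)^{*}u$; then $|Bu|=|\beta||u|$ pointwise. For $\zeta\in\C$ we define the twisted operators
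\[
D_{\zeta}=D+\zeta B\;,\qquad\Box_{\zeta}=(D_{-\bar\zeta})^{*}D_{\zeta}=\Box+\zeta(D^{*}B-B^{*}D)-\zeta^{2}|\beta|^{2}\;.
\]
From now on, a subscript on $\Box$ is this parameter, not the form level. The operators $U=DN^{1/2}$ and $R=BN^{1/2}$ are bounded on $\leb^{2}$, and $U$ is an isometry. On $\leb^{2}_{(0,q)}\oplus(\leb^{2}_{(0,q+1)}\oplus\leb^{2}_{(0,q-1)})$, set
\begin{equation}\label{K}
K_{q}=\begin{pmatrix}R^{*}U-U^{*}R&R^{*}\\ R&0\end{pmatrix}\;,\qquad\kappa_{q}=\lim_{m\to\infty}\|K_{q}^{m}\|_{e}^{1/m}\;.
\end{equation}
A different choice of $\beta$ in \eqref{beta} changes $K_{q}$ by a compact operator. The Schur complement of the lower right entry of $I-\zeta K_{q}$ is
\[
I-\zeta(R^{*}U-U^{*}R)-\zeta^{2}R^{*}R=N^{1/2}\Box_{\zeta}N^{1/2}\;.
\]
So $I-\zeta K_{q}$ is Fredholm if and only if $\Box_{\zeta}:\Hs\to\Hs^{*}$ is.

\begin{theorem}\label{main}
Let $\Omega$ be a smooth bounded pseudoconvex domain in $\C^{n}$, and $1\leq q\leq n$.

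\emph{(a)} For each $t\geq 0$, the a priori estimate
\begin{equation}\label{apriori}
\|u\|_{t}\leq C_{t}\|\Box u\|_{t}\;,\qquad u\in C^{\infty}_{(0,q)}(\overline{\Omega})\cap\dom(\Box)\;,
\end{equation}
is equivalent to the $\leb^{2}$ estimate
\begin{equation}\label{twisted}
\|Du\|\leq C_{t}\left(\|\Box_{t}u\|_{*}+\|u\|_{-1}\right)\;,\qquad u\in\Hs\;.
\end{equation}

\emph{(b)} For each $s\geq 0$, the following are equivalent:
\begin{enumerate}[\rm(i)]
\item $N_{q}$ is continuous on $W^{s}$;
\item the estimates in \emph{(a)} hold for every $t\in[0,s]$;
\item $s\,\kappa_{q}<1$.
\end{enumerate}
In particular, $N_{q}$ is exactly regular if and only if $\kappa_{q}=0$.
\end{theorem}

The proof uses a group of tangential fractional derivatives. We state its properties here and construct it in the appendix (section \ref{app}).

\begin{proposition}\label{group}
There is a self-adjoint operator $H\geq 0$ on the square integrable forms, preserving degree, such that each $E_{\zeta}=e^{\zeta H}$, $\zeta\in\C$, maps the forms smooth on $\overline{\Omega}$ onto themselves, maps $\mathscr{C}$ onto itself, and has the following properties.
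\begin{enumerate}[\rm(1)]
\item $E_{\zeta}DE_{-\zeta}$ extends from $\mathscr{C}$ to an entire family of bounded operators $\tD_{\zeta}:\Hs\to\leb^{2}$, and $\tD_{\zeta}\equiv D_{\zeta}$.
\item Let $\Gamma$ be a differential operator of order zero with coefficients in $C^{\infty}(\overline{\Omega})$. Then $E_{\zeta}\Gamma E_{-\zeta}$ extends to an entire family of bounded operators on $\leb^{2}$, and $E_{\zeta}\Gamma E_{-\zeta}\equiv\Gamma$ as operators from $\Hs$ to $\leb^{2}$.
\item For $s\geq 0$, set $X^{s}=\dom(E_{s})=E_{-s}\leb^{2}$. Then $W^{s}\subset X^{s}$, continuously. Conversely, let $L$ be a scalar elliptic operator of order $m$ with constant coefficients, and let $a\geq 0$, $a+m\geq s$. If $u\in X^{s}$ and $Lu\in W^{a}$, then $u\in W^{s}$, and $\|u\|_{s}\lesssim\|E_{s}u\|+\|Lu\|_{a}$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Set $\tB_{\zeta}=(\tD_{-\bar\zeta})^{*}\tD_{\zeta}:\Hs\to\Hs^{*}$. This family is entire, $\tB_{0}=\Box$, and $\tB_{\zeta}\equiv\Box_{\zeta}$. For $u,v\in\mathscr{C}$,
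\begin{equation}\label{form}
\langle\tB_{\zeta}u,v\rangle=(DE_{-\zeta}u,DE_{\bar\zeta}v)\;.
\end{equation}
When $\Re\zeta\geq 0$, $E_{-\zeta}$ is a contraction on $\leb^{2}$, and $DE_{-\zeta}=E_{-\zeta}\tD_{\zeta}$ shows that it is bounded on $\Hs$. By duality it acts on $\Hs^{*}$. It is injective there, because $E_{-\bar\zeta}\mathscr{C}=\mathscr{C}$ is dense in $\Hs$. From \eqref{form} and density we get, for real $t$ and $\sigma$,
\begin{equation}\label{ident}
\Box E_{-t}=E_{-t}\tB_{t}\ \ (t\geq 0)\;,\qquad\tB_{-t}=(\tB_{t})^{*}\;,\qquad\tB_{t+i\sigma}=E_{i\sigma}\tB_{t}E_{-i\sigma}\;.
\end{equation}
The first identity shows that $\tB_{t}$ is injective for $t\geq 0$. The inclusion $\Hs\to W^{-1}$ is compact and injective, so \eqref{twisted} says that $\Box_{t}$ has closed range and finite dimensional kernel. This property is stable under compact perturbations. Hence \eqref{twisted} is equivalent to
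\begin{equation}\label{below}
\|Dv\|\lesssim\|\tB_{t}v\|_{*}\;,\qquad v\in\Hs\;.
\end{equation}

We now prove (a). Recall that $\Box$ acts on coefficients as $-\Delta/4$. Assume \eqref{below}, and let $u$ be as in \eqref{apriori}. Then $v=E_{t}u\in\mathscr{C}$ and $\tB_{t}v=E_{t}\Box u$. So $\|E_{t}u\|\lesssim\|E_{t}\Box u\|\lesssim\|\Box u\|_{t}$, and Proposition \ref{group}(3), with $L=\Delta$, gives \eqref{apriori}.

For the converse we use a resolvent. Fix $\lambda>(t+2)^{2}\max|\beta|^{2}$, and set $G=(\Box+\lambda)^{-1}$. For real $a$,
\begin{equation}\label{realpart}
\Re\langle\Box_{a}u,u\rangle=\|Du\|^{2}-a^{2}\|Bu\|^{2}\;.
\end{equation}
Thus $\Box_{a}+\lambda$ is invertible when $0\leq a\leq t+2$, and $\tB_{a}+\lambda$ is Fredholm of index zero. The latter operator is injective by \eqref{ident}, hence invertible, and
\begin{equation}\label{res}
GE_{-a}=E_{-a}(\tB_{a}+\lambda)^{-1}\quad\text{on }\Hs^{*}\;.
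\end{equation}
Proposition \ref{group}(3), with $L=\lambda-\Delta/4$, now shows that $G$ is continuous on $W^{a}$ for $0\leq a\leq t+2$. Fix $k\geq 2$ with $2(k-1)\geq t$. The same proposition, with $L=(\lambda-\Delta/4)^{k-1}$, gives
\begin{equation}\label{Gk}
\|G^{k}E_{-t}F\|_{t}\lesssim\|F\|_{*}\;,\qquad F\in\Hs^{*}\;,
\end{equation}
since $G^{k}E_{-t}F\in X^{t}$ and $LG^{k}E_{-t}F=GE_{-t}F\in\leb^{2}$.

Assume \eqref{apriori}. We first extend it to all $y\in\dom(\Box)$ with $y,\Box y\in W^{t}$. It extends to $W^{t+2}\cap\dom(\Box)$, where smooth forms are dense. Indeed, the two boundary conditions prescribe the normal part of $y$ and the tangential part of $\partial y/\partial r$ on $b\Omega$, so a smooth approximation can be corrected by a smooth form with small Cauchy data. In general, write $y=Gf$ with $f\in W^{t}$, and approximate $f$ in $W^{t}$ by smooth forms $f_{l}$. Then $Gf_{l}\in W^{t+2}\cap\dom(\Box)$, while $Gf_{l}\to y$ and $\Box Gf_{l}=f_{l}-\lambda Gf_{l}\to\Box y$ in $W^{t}$.

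Now let $v\in\Hs$, $F=\tB_{t}v$, and $u=E_{-t}v$, so that $\Box u=E_{-t}F$. Iterating $u=G\Box u+\lambda Gu$ gives
\[
u=\sum_{j=1}^{k}\lambda^{j-1}G^{j}E_{-t}F+\lambda^{k}y\;,\qquad y=G^{k}u\;.
\]
By \eqref{Gk}, $y$ and $\Box y=G^{k}E_{-t}F$ are in $W^{t}$, and the extended estimate yields $\|y\|_{t}\lesssim\|F\|_{*}$. The other terms have $X^{t}$--norm $\lesssim\|F\|_{*}$, by \eqref{res}. Therefore $\|v\|=\|E_{t}u\|\lesssim\|F\|_{*}$. Finally, $\|Dv\|\lesssim\|(\tB_{t}+\lambda)v\|_{*}\lesssim\|F\|_{*}$. This is \eqref{below}, and (a) is proved.

We turn to (b). If (i) holds, $N$ is continuous on $W^{t}$ for $0\leq t\leq s$ by interpolation, which gives (ii). If (iii) holds, $\Box_{t}$ is Fredholm for $0\leq t\leq s$, which also gives (ii).

Assume (ii). The operators $\tB_{t}$, $0\leq t\leq s$, depend continuously on $t$ and are bounded below, and $\tB_{0}$ is invertible. By the method of continuity, they are all invertible. If $f\in W^{s}$, then $Nf=E_{-s}\tB_{s}^{-1}E_{s}f\in X^{s}$ and $\Delta Nf=-4f$. Proposition \ref{group}(3) gives (i). Moreover, the last two identities in \eqref{ident} show that $\tB_{\zeta}$ is invertible on the whole strip $|\Re\zeta|\leq s$. This strip contains the disc $|\zeta|\leq s$, so $I-\zeta K_{q}$ is Fredholm on that disc. The essential spectrum of $K_{q}$ is compact, and (iii) follows.
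\end{proof}

\emph{Remark}: Suppose that $N_{q}$ preserves $C^{\infty}(\overline{\Omega})$. Then \eqref{apriori} extends by density to a genuine estimate, so that \eqref{twisted} fails for every $t\geq 1/\kappa_{q}$. To disprove $C^{\infty}$ regularity, it therefore suffices to verify \eqref{twisted} for one such $t$. This is a general form of the strategy in \cite{Ch}.

\smallskip

The form $\alpha$ above belongs to the defining function $-r$. Passing to $-e^{h}r$ replaces it by $\alpha+dh$. For real $h\in C^{\infty}(b\Omega)$, let $\beta_{h}$ be a form as in \eqref{beta}, with $\alpha+dh$ in place of $\alpha$. Let $\lambda_{q}$ be the bottom of the essential spectrum of $\Box$.

\begin{corollary}\label{gauge}
The number $\kappa_{q}$ does not change when $\beta$ is replaced by $\beta_{h}$. If $Z_{q}$ is empty, then $\kappa_{q}=0$. Otherwise,
\begin{equation}\label{bound}
\kappa_{q}\;\leq\;\inf_{h}\big\||\beta_{h}|N_{q}^{1/2}\big\|_{e}\;\leq\;\lambda_{q}^{-1/2}\inf_{h}\max_{Z_{q}}|\beta_{h}|\;.
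\end{equation}
\end{corollary}

\begin{proof}
We show that the set where $\Box_{\zeta}$ is Fredholm does not change. Extend $h$ to a smooth real function on $\overline{\Omega}$. The form $\beta+\dbar h$ produces operators $D'_{\zeta}=e^{-\zeta h}D_{\zeta}e^{\zeta h}$ and $\Box'_{\zeta}=e^{-\zeta h}\Box_{\zeta}e^{\zeta h}$, so this step is harmless. Let $D''_{\zeta}$ and $\Box''_{\zeta}$ belong to $\beta_{h}$. On $b\Omega$, $\beta_{h}-(\beta+\dbar h)=g\,\dbar r$ for some smooth complex $g$. Take a smooth function $f$ that equals $gr$ near $b\Omega$. Because $u\mapsto u_{\mathrm{norm}}$ is compact on $\Hs$, we have $D''_{\zeta}\equiv e^{-\zeta f}D'_{\zeta}e^{\zeta f}$. Hence
\[
\Box''_{\zeta}\equiv e^{-\zeta\bar f}\,(D'_{-\bar\zeta})^{*}e^{\zeta(\bar f-f)}D'_{\zeta}\,e^{\zeta f}\;.
\]
The outer factors are invertible, and we may choose $\max|f|$ as small as we please. So $\Box''_{\zeta}$ is Fredholm if $\Box'_{\zeta}$ is. The converse follows by symmetry.

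If $Z_{q}$ is empty, $R$ and $K_{q}$ are compact. Next, if $t\geq 0$ and $t\,\||\beta_{h}|N^{1/2}\|_{e}<1$, then \eqref{realpart} shows that $N^{1/2}\Box''_{t}N^{1/2}$ has positive definite real part in the Calkin algebra. So $\Box_{t}$ is Fredholm for all such $t$, and Theorem \ref{main} gives the first inequality. For the second, note that $|\beta_{h}|$ differs by a compactness multiplier from a function bounded by $\max_{Z_{q}}|\beta_{h}|$, and that $\|N^{1/2}\|_{e}=\lambda_{q}^{-1/2}$.
\end{proof}

The case where $Z_{q}$ is empty is the theorem of Kohn and Nirenberg (\cite{KN}). Vanishing of the last infimum in \eqref{bound} is an approximate exactness condition of the kind used in \cite{BS93, S08}.

\section{The Bergman projection}\label{secberg}

In this section $q=1$. It costs nothing to include a weight. For real $\varphi\in C^{\infty}(\overline{\Omega})$, let $P^{\varphi}$ be the Bergman projection of $\leb^{2}(\Omega,e^{-\varphi})$, and let $\dbars_{\varphi}$ be the weighted adjoint. Set
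\[
D^{\varphi}=e^{-\varphi/2}(\dbar+\dbars_{\varphi})e^{\varphi/2}=D+\tfrac12\left(\dbar\varphi\wedge+(\dbar\varphi\wedge)^{*}\right)\;.
\]
Then $\|D^{\varphi}u\|$ is an equivalent norm on $\Hs$. Let $D^{\varphi}_{\zeta}=D^{\varphi}+\zeta B$, let $\delta^{\varphi}_{\zeta}$ be its component with values in functions, and let $\Box^{\varphi}_{\zeta}=(D^{\varphi}_{-\bar\zeta})^{*}D^{\varphi}_{\zeta}$. For $\zeta$ near zero, we define operators on $\leb^{2}(\Omega)$ by
\begin{equation}\label{Pi}
\Pi^{\varphi}_{\zeta}=I-\delta^{\varphi}_{\zeta}\,(\Box^{\varphi}_{\zeta})^{-1}(\delta^{\varphi}_{-\bar\zeta})^{*}=\sum_{m\geq 0}\zeta^{m}\,\Pi^{\varphi,m}\;.
\end{equation}
Kohn's formula says that $\Pi^{\varphi}_{0}=e^{-\varphi/2}P^{\varphi}e^{\varphi/2}$. Set
\[
\kappa(\varphi)=\limsup_{m\to\infty}\|\Pi^{\varphi,m}\|_{e}^{1/m}\;.
\]

\begin{theorem}\label{berg}
Let $s\geq 0$. The projection $P^{\varphi}$ is continuous on $W^{s}$ if and only if $s\,\kappa(\varphi)<1$.
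\end{theorem}

\begin{proof}
Let $\mathscr{B}_{a}$ consist of the bounded operators $F$ on $\leb^{2}(\Omega)$ for which $E_{\zeta}FE_{-\zeta}$, defined for imaginary $\zeta$, extends to a holomorphic function $F(\zeta)$ on the strip $|\Re\zeta|<a$. Uniqueness of analytic continuation shows that $\mathscr{B}_{a}$ is an algebra, that $F\mapsto F(\zeta)$ is multiplicative, and that
\begin{equation}\label{Ba}
\begin{gathered}
FE_{-t}=E_{-t}F(t)\ \ (0\leq t<a)\;,\qquad F^{*}(\zeta)=F(-\bar\zeta)^{*}\;,\\
F(t+i\sigma)=E_{i\sigma}F(t)E_{-i\sigma}\;.
\end{gathered}
\end{equation}
Multiplication by a function in $C^{\infty}(\overline{\Omega})$ belongs to every $\mathscr{B}_{a}$, by Proposition \ref{group}(2).

Define $\tD^{\varphi}_{\zeta}=E_{\zeta}D^{\varphi}E_{-\zeta}$, and form $\tB^{\varphi}_{\zeta}$ from it as before. Then $\tD^{\varphi}_{\zeta}\equiv D^{\varphi}_{\zeta}$, and the identities \eqref{ident} hold for $\tB^{\varphi}_{\zeta}$. If $\tB^{\varphi}_{\zeta}$ is invertible on the strip $|\Re\zeta|<a$, then $\Pi^{\varphi}_{0}\in\mathscr{B}_{a}$: its continuation is given by \eqref{Pi} with tildes on the operators. We use this in two ways.

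First, it applies when $a$ is small, and shows that $\Pi^{\varphi}_{0}(\zeta)\equiv\Pi^{\varphi}_{\zeta}$ near zero. Write $P=P^{\varphi}$ for the rest of the proof. The factors $e^{\pm\varphi/2}$ give entire invertible families. So $1/\kappa(\varphi)$ is the radius of the largest disc about zero to which $P(\zeta)$ continues holomorphically as a function with values in the Calkin algebra.

Second, it applies for any given $a$ to the weight $\psi=\lambda|z|^{2}$, if $\lambda>2a^{2}\max|\beta|^{2}$. Indeed, $\|D^{\psi}u\|^{2}\geq\lambda\|u\|^{2}$ by the Kohn--Morrey--H\"{o}rmander formula. As in \eqref{realpart}, $\Box^{\psi}_{t}$ is then coercive for $0\leq t\leq a$. So $\tB^{\psi}_{t}$ has index zero and is injective, and \eqref{ident} gives invertibility on the strip. Thus $S:=P^{\psi}\in\mathscr{B}_{a}$.

Let $w=e^{\varphi-\psi}$. Pairing with holomorphic functions shows that $PwSw^{-1}=P$, and that $Sw^{-1}Pw$ is the identity on the Bergman space (compare \cite{BS90}). Consequently the operator $A=Sw^{-1}S+I-S\in\mathscr{B}_{a}$ is invertible on $\leb^{2}(\Omega)$, with
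\begin{equation}\label{A}
A^{-1}=PwS+I-S\;,\qquad P=A^{-1}Sw^{-1}\;.
\end{equation}
By \eqref{Ba}, $A(t)$ is injective for $0\leq t<a$, and it is invertible exactly when $A^{-1}$ preserves $X^{t}$. Note also that holomorphic functions in $X^{t}$ belong to $W^{t}$, by Proposition \ref{group}(3).

Assume that $s\,\kappa(\varphi)<1$, and choose $a>s$ with $a\,\kappa(\varphi)<1$. The first formula in \eqref{A} expresses $A(\zeta)^{-1}$, for small $\zeta$, through $P(\zeta)$. In the Calkin algebra this expression continues to the disc $|\zeta|<a$, and it remains a two-sided inverse of $A(\zeta)$. So $A(t)$ is Fredholm for $0\leq t\leq s$. Its index is zero by continuity, so $A(s)$ is invertible. By \eqref{A}, $P$ is continuous on $X^{s}$, and therefore on $W^{s}$.

Conversely, assume that $P$ is continuous on $W^{s}$, and choose $a>s$. For $0\leq t\leq s$, $S$ maps $X^{t}$ into $W^{t}$, and $P$ preserves $W^{t}$. By \eqref{A}, $A^{-1}$ preserves $X^{t}$, so $A(t)$ is invertible. It remains invertible for $0\leq t<s'$, for some $s'\in(s,a)$. Since $A^{*}=e^{-\psi}Ae^{\psi}$, \eqref{Ba} gives invertibility on the strip $|\Re\zeta|<s'$. The second formula in \eqref{A} then continues $P(\zeta)$ to this strip. Hence $s'\kappa(\varphi)\leq 1$, and $s\,\kappa(\varphi)<1$.
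\end{proof}

\begin{corollary}\label{weights}
Let $\varphi\in C^{\infty}(\overline{\Omega})$ be real. The set of $\tau\in\R$ for which $P^{\tau\varphi}$ is exactly regular is either all of $\R$ or polar.
\end{corollary}

\begin{proof}
$D^{\tau\varphi}_{\zeta}$ is affine in $\tau$. We allow complex $\tau$ in \eqref{Pi}, putting $\bar\tau$ in the factors whose adjoint is taken. The result is holomorphic in $(\tau,\zeta)$ near $V\times\{0\}$, for some connected open neighborhood $V$ of $\R$ in $\C$. The functions $m^{-1}\log\|\Pi^{\tau\varphi,m}\|_{e}$ are subharmonic on $V$ (or identically $-\infty$), and locally uniformly bounded above by Cauchy's estimates. Let $u$ be their upper limit. By the Brelot--Cartan theorem (\cite{Ran}, Section 3.4), the upper regularization $u^{*}$ is subharmonic or identically $-\infty$, and equals $u$ outside a polar set. So $u=-\infty$ either everywhere or only on a polar set. Now apply Theorem \ref{berg}.
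\end{proof}

In particular, if the unweighted projection is not exactly regular, then neither are Kohn's projections $P^{\tau|z|^{2}}$, except possibly for a polar set of $\tau$. This is so although their critical exponents tend to infinity with $\tau$.

\section{Localization on the obstruction to compactness}

Compactness of $N_{q}$ is a local property. For regularity, the connected components of $Z_{q}$ take the place of points.

\begin{theorem}\label{local}
Let $s\geq 0$. Assume that every connected component $Y$ of $Z_{q}$ has a neighborhood in which $\Omega$ coincides with a smooth bounded pseudoconvex domain $\Omega_{Y}$. If $N_{q}$ is continuous on $W^{s}$ for each $\Omega_{Y}$, then it is continuous on $W^{s}$ for $\Omega$. When $q=1$, the same statement holds for the Bergman projections.
\end{theorem}

\begin{proof}
For small $\zeta$, write $N_{\zeta}=\Box_{\zeta}^{-1}=\sum\zeta^{m}N^{(m)}:\Hs^{*}\to\Hs$. Modulo compact operators, this series converges on every disc about zero where $\Box_{\zeta}$ is Fredholm. Conversely, on a disc where it converges, its sum inverts $\Box_{\zeta}$ by analytic continuation. Therefore
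\begin{equation}\label{hadamard}
\kappa_{q}=\limsup_{m\to\infty}\|N^{(m)}\|_{e}^{1/m}\;.
\end{equation}

A component of a compact set has a basis of relative neighborhoods that are both open and closed. So $Z_{q}$ is a disjoint union of finitely many compact sets $Z^{j}$, where $Z^{j}$ lies in an open set $V_{j}$ in which $\Omega$ coincides with one of the given domains, say $\Omega_{j}$. We mark objects on $\Omega_{j}$ with a superscript $j$. Multiplication by a function in $C^{\infty}_{0}(V_{j})$ maps $\Hs$ to $\Hs^{j}$ and $\Hs^{j}$ to $\Hs$. Hence the two domains have the same set $Z_{q}$ inside $V_{j}$.

Choose real $\chi_{j}\in C^{\infty}_{0}(V_{j})$, equal to one near $Z^{j}$ and zero near $Z_{q}\setminus Z^{j}$. The derivatives of $\chi_{j}$ are compactness multipliers on both domains, and $\beta=\beta^{j}$ on $b\Omega\cap V_{j}$. Therefore
\[
D_{\zeta}\chi_{j}\equiv\chi_{j}D^{j}_{\zeta}\;,\qquad D^{j}_{\zeta}\chi_{j}\equiv\chi_{j}D_{\zeta}\;.
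\]
Combining the first relation with the adjoint of the second (at $-\bar\zeta$) gives $\Box_{\zeta}\chi_{j}\equiv\chi_{j}\Box^{j}_{\zeta}$. Thus $N_{\zeta}\chi_{j}\equiv\chi_{j}N^{j}_{\zeta}$ for small $\zeta$.

The function $\chi_{0}=1-\sum\chi_{j}^{2}$ vanishes near $Z_{q}$. So $D_{\zeta}\chi_{0}\equiv\chi_{0}D$ and $D\chi_{0}\equiv\chi_{0}D_{\zeta}$, and the same computation gives $N_{\zeta}\chi_{0}\equiv\chi_{0}N$. Adding up, we find
\[
N_{\zeta}\equiv\chi_{0}N+\sum_{j}\chi_{j}N^{j}_{\zeta}\chi_{j}\;.
\]
The first term does not depend on $\zeta$. By \eqref{hadamard}, $\kappa_{q}\leq\max_{j}\kappa_{q}^{j}$, and Theorem \ref{main} gives the claim for $N_{q}$.

For $q=1$, we insert the same relations into \eqref{Pi}, with $\varphi=0$. This gives $\Pi_{\zeta}\equiv\chi_{0}P+\sum_{j}\chi_{j}\Pi^{j}_{\zeta}\chi_{j}$, and Theorem \ref{berg} applies.
\end{proof}

\emph{Remark}: When the components are separated by points of finite type, a result of this kind for $N_{q}$ follows from the usual pseudolocal estimates. Theorem \ref{local} assumes no local regularity off $Z_{q}$. In the setting of \cite{AS}, it applies to a smooth pseudoconvex domain $\Omega$ obtained from $\Omega_{1}\cap\Omega_{2}$ by rounding the corner inside a compact neighborhood of $b\Omega_{1}\cap b\Omega_{2}$. If that neighborhood misses the set $Z_{q}$ of $\Omega$, then exact regularity of $N_{q}$ passes from $\Omega_{1}$ and $\Omega_{2}$ to $\Omega$.

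\section{Appendix}\label{app}

We prove Proposition \ref{group}. Let $M=b\Omega$. For small $\delta$, the normal lines identify the collar $\{0\leq r<3\delta\}$ with $M\times[0,3\delta)$. Using Cartesian coefficients, we view a form on the collar as a function of $r$ whose values are sections of the trivial bundle $\mathcal{V}=\bigoplus_{p}\Lambda^{0,p}$ over $M$. Multiplication by the square root of the Jacobian identifies the square integrable forms with $\leb^{2}(dr;\leb^{2}(M,\mathcal{V}))$. It changes first order operators only by terms of order zero.

Set $e=2\,\dbar r\wedge$ and $e_{k}=d\bar z_{k}\wedge$. Then $ee^{*}+e^{*}e=I$, and $e$ does not depend on $r$, since $\nabla r$ is constant along normals. A smooth form is in $\dom(\dbars)$ exactly when $e^{*}u=0$ on $M$. We have $\dbar=\frac12e(\partial_{r}+iT)+\sum e_{k}\overline{Y_{k}}$, and there is an adjoint formula for $\dbars$. So
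\begin{equation}\label{Dcollar}
\begin{gathered}
D=\tfrac12(e-e^{*})\partial_{r}+D'(r)\;,\\
D'(r)=\tfrac{i}{2}(e+e^{*})T+\sum_{k}\left(e_{k}\overline{Y_{k}}-e_{k}^{*}Y_{k}\right)+\text{order zero}\;,
\end{gathered}
\end{equation}
where $D'(r)$ is a smooth family of differential operators on $M$.

The bundle $\mathcal{V}$ is the orthogonal sum of $\ker e^{*}$ and its isometric image under $e$. Choose a degree preserving metric connection on $\ker e^{*}$, and transport it by $e$ to the second summand. For the resulting connection $\nabla$, the operator $\Lambda=(I+\nabla^{*}\nabla)^{1/2}$ on $M$ commutes with $e$ and $e^{*}$. Choose a smooth $\chi$ with $0\leq\chi\leq 1$, $\chi=1$ on $[0,\delta]$, and $\chi=0$ on $[2\delta,\infty)$. We define
\[
H=\chi(r)\log\Lambda\;,\qquad E_{\zeta}=\Lambda^{\zeta\chi(r)}\;,
\]
with $H=0$ off the collar. These operators preserve smoothness, and $E_{\zeta}\mathscr{C}=\mathscr{C}$ because they commute with $e^{*}$.

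By Seeley's theorem (\cite{See}), $\Lambda^{w}$ is a classical pseudodifferential operator of order $w$. The symbol of $\log\Lambda$ is the scalar $\log|\xi|$ plus a classical symbol of order $-1$. So commutation with $\log\Lambda$ lowers the order of a classical operator by one. For a differential operator $X$ of order at most one on $M$, Taylor's formula reads
\begin{equation}\label{taylor}
\Lambda^{w}X\Lambda^{-w}=X+w[\log\Lambda,X]+\int_{0}^{w}(w-v)\Lambda^{v}\big[\log\Lambda,[\log\Lambda,X]\big]\Lambda^{-v}\,dv\;.
\end{equation}
The integral, applied to $u$, is $O(\|\Lambda^{-1}u\|)$, uniformly for bounded $w$ and for $X$ in a bounded family.

Next we claim that the following maps are compact from $\Hs$ to $\leb^{2}$ of the collar:
\begin{equation}\label{cpt}
u\ \longmapsto\ ru\;,\quad\Lambda^{-1}u\;,\quad\chi'(r)(\log\Lambda)u\;,\quad\Lambda^{-1}\overline{Y_{k}}u\;,\quad\Lambda^{-1}Y_{k}u\;.
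\end{equation}
The first is compact because $r$ vanishes on $M$. For the second, $\partial_{r}+iT$ is of type $(0,1)$, so \eqref{basic} bounds $\Lambda^{-1}u$ in $W^{1}$, and Rellich's lemma applies. For the third and fourth, \eqref{basic} gives
\begin{align*}
\|\chi'(\log\Lambda)u\|^{2}&\lesssim\|\chi'\Lambda u\|\,\|\chi'u\|\lesssim\|Du\|\,\|ru\|\;,\\
\|\Lambda^{-1}\overline{Y_{k}}u\|^{2}&=(\overline{Y_{k}}u,\Lambda^{-2}\overline{Y_{k}}u)\lesssim\|Du\|\,\|\Lambda^{-1}u\|\;.
\end{align*}
Finally, $Y_{k}^{*}\Lambda^{-2}Y_{k}$ and $\overline{Y_{k}}^{*}\Lambda^{-2}\overline{Y_{k}}$ have the same principal symbol. Therefore
\[
\|\Lambda^{-1}Y_{k}u\|^{2}=\|\Lambda^{-1}\overline{Y_{k}}u\|^{2}+O(\|u\|\,\|\Lambda^{-1}u\|)\;,
\]
and the claim follows. We call an operator \emph{negligible} if the norm of its value at $u$ is dominated by the sum of the norms of the forms in \eqref{cpt}. Negligible operators are compact on $\Hs$.

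Part (2) follows from \eqref{taylor}, since $[\log\Lambda,\Gamma]$ has order $-1$. Here and in part (1), the family is locally bounded and has entire matrix coefficients on smooth forms, so it is entire in norm.

For part (1), recall that $\Lambda$ commutes with the coefficient of $\partial_{r}$ in \eqref{Dcollar}. Hence, with $w=\zeta\chi(r)$,
\[
E_{\zeta}DE_{-\zeta}-D=-\tfrac{\zeta}{2}\chi'(e-e^{*})\log\Lambda+\Lambda^{w}D'(r)\Lambda^{-w}-D'(r)\;.
\]
By \eqref{taylor}, this equals $\zeta\chi[\log\Lambda,D'(r)]$ up to a negligible operator, locally uniformly in $\zeta$. The terms $[\log\Lambda,e_{k}]\overline{Y_{k}}$ and $[\log\Lambda,e_{k}^{*}]Y_{k}$ are negligible, and $[\log\Lambda,e+e^{*}]=0$. So, up to a negligible operator, $[\log\Lambda,D'(r)]$ equals
\begin{equation}\label{comm}
\tfrac{i}{2}(e+e^{*})[\log\Lambda,T]+\sum_{k}\left(e_{k}[\log\Lambda,\overline{Y_{k}}]-e_{k}^{*}[\log\Lambda,Y_{k}]\right)\;.
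\end{equation}
These commutators have order zero and depend smoothly on $r$. We may evaluate them at $r=0$, with an error $O(\|ru\|)$.

For a vector field $X$ on $M$, the principal symbol of $[\log\Lambda,X]$ is the Poisson bracket $\{\log|\xi|,\xi(X)\}$. Locally, $|\xi|^{2}=\xi(T)^{2}+\sum\xi(X_{j})^{2}$, where the $X_{j}$ are a real orthonormal frame of the complex tangent space. On the set $\Sigma$ of nonzero multiples of $\theta$, all the $\xi(X_{j})$ vanish. There
\[
\{\log|\xi|,\xi(X)\}=\frac{\xi([T,X])}{\xi(T)}=\theta([T,X])\;.
\]
The principal symbol of $[\log\Lambda,X]-\theta([T,X])$ thus vanishes on $\Sigma$. This operator is then a sum of operators of order $-1$ composed with $Y_{k}$, with $\overline{Y_{k}}$, or with the identity. It is negligible: replacing these fields at $r=0$ by those at level $r$ again costs $O(\|ru\|)$. Since $\alpha$ is real, \eqref{comm} equals
\[
\sum_{k}\left(\alpha(\overline{Y_{k}})e_{k}-\alpha(Y_{k})e_{k}^{*}\right)=B\big|_{r=0}
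\]
up to a negligible operator. The coefficients of $\chi B|_{r=0}-B$ vanish on $M$, so this difference is compact on $\Hs$. Part (1) is proved.

It remains to prove part (3). On the collar, $\|E_{s}u\|\leq\|\Lambda^{s}u\|\lesssim\|u\|_{s}$, which gives the inclusion. Conversely, let $u\in X^{s}$ and $Lu\in W^{a}$. Inside $\Omega$, $u\in W^{a+m}_{\mathrm{loc}}\subset W^{s}_{\mathrm{loc}}$ by ellipticity. Where $r<\delta$, $u$ has $s$ tangential derivatives in $\leb^{2}$; that is, it lies in H\"{o}rmander's space $\overline{H}^{\mathrm{loc}}_{(0,s)}$. We now use partial hypoellipticity (\cite{H85}, Theorem B.2.9): if the boundary is noncharacteristic for an operator $L$ of order $m$, and if $u\in\overline{H}^{\mathrm{loc}}_{(0,s)}$, $Lu\in\overline{H}^{\mathrm{loc}}_{(a,0)}$, and $s\leq a+m$, then $u\in\overline{H}^{\mathrm{loc}}_{(s,0)}$. Hence $u\in W^{s}$. The estimate follows from the closed graph theorem. \qed

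\begin{thebibliography}{99}

\bibitem{AS} M.~Ayy\"{u}r\"{u} and E.~J.~Straube, Compactness of the $\dbar$-Neumann operator on the intersection of two domains, arXiv:1408.6134.

\bibitem{Bar} D.~E.~Barrett, Behavior of the Bergman projection on the Diederich--Forn\ae ss worm, \emph{Acta Math.} 168 (1992), 1--10.

\bibitem{BB} S.~R.~Bell and H.~P.~Boas, Regularity of the Bergman projection and duality of holomorphic function spaces, \emph{Math. Ann.} 267 (1984), 473--478.

\bibitem{BC} B.~Berndtsson and Ph.~Charpentier, A Sobolev mapping property of the Bergman kernel, \emph{Math. Z.} 235 (2000), 1--10.

\bibitem{BS90} H.~P.~Boas and E.~J.~Straube, Equivalence of regularity for the Bergman projection and the $\dbar$-Neumann operator, \emph{Manuscripta Math.} 67 (1990), 25--33.

\bibitem{BS91} H.~P.~Boas and E.~J.~Straube, Sobolev estimates for the $\dbar$-Neumann operator on domains in $\C^{n}$ admitting a defining function that is plurisubharmonic on the boundary, \emph{Math. Z.} 206 (1991), 81--88.

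\bibitem{BS93} H.~P.~Boas and E.~J.~Straube, De Rham cohomology of manifolds containing the points of infinite type, and Sobolev estimates for the $\dbar$-Neumann problem, \emph{J. Geom. Anal.} 3 (1993), 225--235.

\bibitem{CS} M.~\c{C}elik and E.~J.~Straube, Observations regarding compactness in the $\dbar$-Neumann problem, \emph{Complex Var. Elliptic Equ.} 54 (2009), 173--186.

\bibitem{Ch} M.~Christ, Global $C^{\infty}$ irregularity of the $\dbar$-Neumann problem for worm domains, \emph{J. Amer. Math. Soc.} 9 (1996), 1171--1185.

\bibitem{Har} P.~S.~Harrington, Global regularity for the $\dbar$-Neumann operator and bounded plurisubharmonic exhaustion functions, \emph{Adv. Math.} 228 (2011), 2522--2551.

\bibitem{HL} P.~S.~Harrington and B.~Liu, The $\dbar$-Neumann operator with the Sobolev norm of integer orders, arXiv:1905.04238.

\bibitem{H65} L.~H\"{o}rmander, $L^{2}$ estimates and existence theorems for the $\dbar$ operator, \emph{Acta Math.} 113 (1965), 89--152.

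\bibitem{H85} L.~H\"{o}rmander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

\bibitem{K73} J.~J.~Kohn, Global regularity for $\dbar$ on weakly pseudo-convex manifolds, \emph{Trans. Amer. Math. Soc.} 181 (1973), 273--292.

\bibitem{K99} J.~J.~Kohn, Quantitative estimates for global regularity, in \emph{Analysis and Geometry in Several Complex Variables}, Birkh\"{a}user, 1999, 97--128.

\bibitem{K\string N}\end{thebibliography}
\vspace{-2\baselineskip}
\begin{thebibliography}{99}
\setcounter{enumiv}{15}

\bibitem{KN} J.~J.~Kohn and L.~Nirenberg, Non-coercive boundary value problems, \emph{Comm. Pure Appl. Math.} 18 (1965), 443--492.

\bibitem{Kon} V.~A.~Kondrat'ev, Boundary value problems for elliptic equations in domains with conical or angular points, \emph{Trudy Moskov. Mat. Ob\v{s}\v{c}.} 16 (1967), 209--292.

\bibitem{LS} B.~Liu and E.~J.~Straube, Diederich--Forn\ae ss index and global regularity in the $\dbar$--Neumann problem: domains with comparable Levi eigenvalues, arXiv:2207.14197.

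\bibitem{Ran} T.~Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

\bibitem{See} R.~T.~Seeley, Complex powers of an elliptic operator, \emph{Proc. Sympos. Pure Math.} 10 (1967), 288--307.

\bibitem{Sn} I.~Ja.~\v{S}ne\u{\i}berg, Spectral properties of linear operators in interpolation families of Banach spaces, \emph{Mat. Issled.} 9 (1974), 214--229.

\bibitem{S08} E.~J.~Straube, A sufficient condition for global regularity of the $\dbar$-Neumann operator, \emph{Adv. Math.} 217 (2008), 1072--1095.

\bibitem{S10} E.~J.~Straube, \emph{Lectures on the $\leb^{2}$-Sobolev Theory of the $\dbar$-Neumann Problem}, European Mathematical Society, 2010.

\bibitem{WYZ25} Q.~Wang, Y.~Yuan, and X.~Zhang, Sobolev regularity for the $\dbar$-Neumann operator and transverse vector fields, arXiv:2506.10372.

\bibitem{WYZ26} Q.~Wang, Y.~Yuan, and X.~Zhang, Analytic discs and compactness of the $\dbar$-Neumann operator, arXiv:2609.01561.

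\end{thebibliography}

\end{document}
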